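\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\numberwithin{equation}{section}
\newcommand{\om}{\omega}
\newcommand{\we}{\wedge}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}

\title[Complete K\"ahler manifolds of finite volume]{Monge--Amp\`ere equations and algebraicity on complete K\"ahler manifolds of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We solve the complex Monge--Amp\`ere equation on every complete K\"ahler manifold of finite volume, for every non-pluripolar measure of the right mass, and show that the solution is unique in a natural class. No curvature bound or compactification is assumed. We then prove a Kodaira embedding theorem for such manifolds when the Ricci curvature is bounded. In particular, a complete K\"ahler--Einstein manifold with negative Einstein constant, finite volume and finite Betti numbers is quasi-projective, with no assumption on its sectional curvature or its ends.
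\end{abstract}
\maketitle

\section{Introduction}

On a compact K\"ahler manifold the equation $(\om+dd^cu)^n=\mu$ is well understood when $\mu$ vanishes on pluripolar sets. Guedj and Zeriahi \cite{GZ} found a solution in the class $\cE(X,\om)$ of potentials of full mass. Uniqueness was proved by Calabi for smooth metrics, by B\l ocki \cite{Bl} for bounded potentials, and by Dinew \cite{Di2} in the whole class. These results were later carried over to big classes \cite{BEGZ} and to prescribed singularities \cite{DDL}.

All this takes place on a compact manifold. On open manifolds the equation has mainly been solved for metrics of bounded geometry or with a model at infinity, as in \cite{CY,TY,Au}. One would like to do without such information, since the structure at infinity is often the very thing to be determined. Our first result shows that completeness and finite volume are enough.

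Let $(X,\om)$ be a connected complete K\"ahler manifold of dimension $n$ with
\[V:=\int_X\om^n<\infty .\]
Let $\cP(X,\om)$ be the set of $\om$-psh functions which are limits in $L^1_{loc}$ of bounded $\om$-psh functions. Its elements may be unbounded above as well as below. Let $\cE(X,\om)$ consist of those $u\in\cP(X,\om)$ whose non-pluripolar Monge--Amp\`ere measure $\om_u^n$ has mass $V$. For compact $X$ this is the usual class.

\begin{theorem}\label{ma}
Let $\mu$ be a positive Borel measure on $X$ of mass $V$ which vanishes on pluripolar sets. Then there is $u\in\cE(X,\om)$ with $\om_u^n=\mu$, and $u$ is unique up to an additive constant.
\end{theorem}

The reason behind the theorem is that $\cP(X,\om)$ is compact modulo constants, just as if $X$ were compact. This leads to the old problem of whether $X$ really can be compactified.

Siu and Yau \cite{SY} compactified complete K\"ahler manifolds of finite volume and pinched negative sectional curvature. Nadel and Tsuji \cite{NT} treated negative Ricci curvature under a strong pseudoconcavity assumption on the ends. Mok and Zhong \cite{MZ} proved that $X$ is quasi-projective if it has finite volume, negative Ricci curvature, finite topological type and bounded sectional curvature; see also Yeung \cite{Ye}, where the last bound is kept. The Einstein equation gives no bound on the sectional curvature and no evident concavity. So these theorems do not cover general K\"ahler--Einstein manifolds of finite volume. The following one does.

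\begin{theorem}\label{alg}
Let $(X,\om)$ be a connected complete K\"ahler manifold of finite volume and bounded Ricci curvature. Let $L$ be a Hermitian holomorphic line bundle whose curvature form satisfies $\om\le\Theta\le\Lambda\om$ for some constant $\Lambda$.
\begin{enumerate}
\item Every compact subset of $X$ lies in an open set $X'$, with analytic complement, which is embedded as a smooth quasi-projective variety by the sections of a power of $L$.
\item If the even Betti numbers of $X$ are finite, one can take $X'=X$.
\end{enumerate}
\end{theorem}

If $-C\om\le\Ric\om\le-c\,\om$ with $c>0$, the theorem applies to a power of the canonical bundle. Conversely, every quasi-projective manifold carries a pair $(\om,L)$ as above. We thus obtain a metric characterization of quasi-projective manifolds (Corollary \ref{char}).

The uniqueness proof follows Dinew's mass concentration argument \cite{Di2}, adjusted to potentials that are not bounded above. The plan of the proof of Theorem \ref{alg}, from a bound on vanishing orders to affine charts, goes back to Mok \cite{Mo}, Demailly \cite{De2} and Mok--Zhong \cite{MZ}. The use of Betti numbers is taken from \cite{De2}. What lets us drop the sectional curvature is that we work only with exponentially decaying sections. All the estimates needed for a chart then become polynomial in the norm of a single section, however badly the metric collapses.

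\section{Preliminaries}

We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$, $\om_u=\om+dd^cu$ and $u^t=\max(u,-t)$. We write $\cB$ for the set of bounded $\om$-psh functions, and $\cP,\cE$ for the classes above. The set $\cP$ is closed, convex and stable under maxima. It contains every $\om$-psh function that is bounded above.

Fix $o\in X$ and a smooth function $\varrho\ge0$ with $|\varrho-\operatorname{dist}(o,\cdot)|\le1$ and $|\nabla\varrho|\le2$. Let $\theta$ be a smooth non-increasing function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. As in Gaffney \cite{Ga}, the functions $\eta_R=\theta(\varrho/R)$ have compact support, increase to $1$, and satisfy $d\eta_R\we d^c\eta_R\le CR^{-2}\om$.

We use the following local facts about locally bounded $\om$-psh functions. Here $\nu$ is a positive Radon measure vanishing on pluripolar sets.

\begin{enumerate}
\item[(P1)] The products $\om_{u_1}\we\dots\we\om_{u_n}$ are local in the plurifine topology. For continuous $g$, the measures $g(u_1)\,\om_{u_1}\we\dots\we\om_{u_n}$, $g(u_1)\,\om\we\om_{u_2}\we\dots\we\om_{u_n}$ and $g(u_1)\,du_1\we d^cu_1\we\om_{u_2}\we\dots\we\om_{u_n}$ converge weakly along locally uniformly bounded sequences that converge locally in capacity. This includes monotone sequences \cite{BT1,BT2,Xi}.
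\item[(P2)] Let $G\ge0$ be continuous and let $v_j$ be locally uniformly bounded above. If $\om_{v_j}^n\ge G(v_j)\nu$ for all $j$, then $(\sup_jv_j)^*$ satisfies the same inequality. This follows from (P1) and Demailly's inequality $\om_{\max(u,v)}^n\ge1_{\{u\ge v\}}\om_u^n+1_{\{u<v\}}\om_v^n$.
\item[(P3)] If $\om_{u_i}^n\ge f_i\nu$ with $f_i\ge0$, then $\om_{u_1}\we\dots\we\om_{u_n}\ge(f_1\cdots f_n)^{1/n}\nu$ \cite{Di1}.
\item[(P4)] Locally $\nu=f(dd^c\psi)^n$ with $\psi$ bounded psh and $f$ integrable \cite{Ce}.
\item[(P5)] Let $\varepsilon>0$ and $v\in\cB$ with $\om_v^n\ge e^{\varepsilon v}\nu$. For a small coordinate ball $B$ there is $\hat v\in\cB$ with $\hat v\ge v$, $\hat v=v$ off $B$, and $\om_{\hat v}^n=e^{\varepsilon\hat v}\nu$ in $B$.
\end{enumerate}

The last fact is the usual balayage. By \cite{Ko} the Dirichlet problem for this equation is solvable when $\nu$ is restricted to a compact subset of $B$ and the boundary data are continuous. One lets the compact sets increase and the data decrease to $v$. By the local comparison principle the solutions decrease and stay above $v$.

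The first lemma says that no mass is lost at infinity.

\begin{lemma}\label{mass}
If $u_1,\dots,u_n\in\cP$ are bounded below, then $\int_X\om_{u_1}\we\dots\we\om_{u_n}=V$.
\end{lemma}

\begin{proof}
Let $T$ be a product of $n-1$ currents $\om_v$ with $v\in\cB$, and suppose that $\int\om\we T=V$. Let $u\in\cB$, $0\le u\le M$, and put $E_R=\int\eta_R^2\,du\we d^cu\we T$. By Stokes' theorem and the Cauchy--Schwarz inequality,
\[0\le\int\eta_R^2u\,\om_u\we T\le MV-E_R+CMR^{-1}(E_RV)^{1/2}.\]
Hence $\int du\we d^cu\we T<\infty$. It follows that $\int g(u)\,d\eta_R\we d^cu\we T\to0$ for every $g\in C^1(\mathbb R)$. Taking $g=1$ gives $\int\om_u\we T=V$, so the lemma holds for bounded functions by induction. For general $g$ we get
\begin{equation}\label{stokes}
\int_Xg'(u)\,du\we d^cu\we T=\int_Xg(u)(\om-\om_u)\we T,\qquad u\in\cB .
\end{equation}

Any $u\in\cP$ with $u\ge0$ is a limit, locally in capacity, of a locally uniformly bounded sequence of non-negative functions from $\cB$. Indeed, take $0\le v_j\in\cB$ tending to $u$ in $L^1_{loc}$. As $l\to\infty$, the functions $\max_{k\le j\le l}v_j$ increase almost everywhere to $(\sup_{j\ge k}v_j)^*$. The latter decrease to $u$, and we take a diagonal sequence.

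We now use induction on the number of non-constant $u_i$. We may assume that all $u_i\ge0$ and that $\int\om\we T=V$ for $T=\om_{u_2}\we\dots\we\om_{u_n}$. Put $u=u_1$ and, for $t>0$,
\[I_t=\frac1t\int e^{-u/t}\,du\we d^cu\we T+\int e^{-u/t}\om\we T .\]
For bounded functions, \eqref{stokes} with $g(s)=1-e^{-s/t}$ gives $I_t\le V$. By (P1) and the approximation above, this bound holds in general. So the term $\int e^{-u/t}d\eta_R\we d^cu\we T$ again tends to $0$, and Stokes' theorem gives $\int e^{-u/t}\om_u\we T=I_t$. Therefore
\[\int e^{-u/t}\om\we T\le\int e^{-u/t}\om_u\we T\le V,\]
and we let $t\to\infty$.
\end{proof}

Fix a small coordinate ball $B_0$ around $o$ and let $\cP_0=\{u\in\cP:\int_{B_0}u\,\om^n=0\}$.

\begin{lemma}\label{compact}
The set $\cP_0$ is compact in $L^1_{loc}$. In particular it is locally uniformly bounded above, and the Lelong numbers at $o$ of the functions in $\cP$ are bounded.
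\end{lemma}

\begin{proof}
It suffices to prove relative compactness of the family of $u\in\cB$ having $0$ as a median on $B_0$. We use a truncation familiar from elliptic equations with measure data. Apply \eqref{stokes} with $T=\om^{n-1}$, $g(0)=0$ and $g'(s)=(1+|s|)^{-3/2}$. Since $|g|\le2$, the functions $w=(1+\max(u,0))^{1/4}-1$ have uniformly bounded Dirichlet integrals. They vanish on at least half of $B_0$, so by the Poincar\'e inequality they are bounded in $L^2_{loc}$. Thus $\max(u,0)^{1/2}$ is bounded in $L^1_{loc}$.

The sub-mean value inequality for non-negative subharmonic functions holds, with a constant, for every positive exponent. Hence the family is locally uniformly bounded above. As $u\ge0$ on at least half of $B_0$, no sequence in it tends to $-\infty$ locally uniformly. So it is relatively compact.
\end{proof}

For arbitrary $u_i\in\cP$, the product $\om_{u_1}\we\dots\we\om_{u_n}$ means the non-pluripolar one: the increasing limit of the restrictions of $\om_{u_1^t}\we\dots\we\om_{u_n^t}$ to $\bigcap_i\{u_i>-t\}$. By Lemma \ref{mass} its mass is at most $V$. It is multilinear, local in the plurifine topology and vanishes on pluripolar sets \cite{BEGZ}. By truncation it satisfies (P3).

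\begin{theorem}[comparison principle]\label{comp}
If $u_1,\dots,u_n\in\cE$, then $\om_{u_1}\we\dots\we\om_{u_n}$ has mass $V$. In particular $\cE$ is convex. If also $u,v\in\cE$, $1\le k\le n$ and $T=\om_{u_1}\we\dots\we\om_{u_{n-k}}$, then
\begin{equation}\label{cp}
\int_{\{u<v\}}\om_v^k\we T\le\int_{\{u<v\}}\om_u^k\we T .
\end{equation}
\end{theorem}

\begin{proof}
Suppose first that all the functions are bounded below. By Lemma \ref{mass} and (P1),
\[V=\int\om_{\max(u,v)}^k\we T\ge\int_{\{u<v\}}\om_v^k\we T+V-\int_{\{u\le v\}}\om_u^k\we T .\]
Replacing $v$ by $v-\varepsilon$ and letting $\varepsilon\searrow0$ gives \eqref{cp} in this case.

Now let $u_i\in\cE$ and put $w=\frac1{4n}\sum_iu_i^t$. Then $w\in\cP$ and $w\ge-t/4$. The set $\{u_1^t<w-t/2\}$ contains $\{u_1\le-t\}$ and is contained in $D_t=\{u_1<-t/4\}\cup\{\max_iu_i>t\}$. By the case just proved,
\[(4n)^{-n}\int_{\{u_1\le-t\}}\om_{u_1^t}\we\dots\we\om_{u_n^t}\le\int_{\{u_1\le-t\}}\om_w^n\le\int_{D_t}\om_{u_1^t}^n=\int_{D_t}\om_{u_1}^n .\]
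The equality holds because both measures have mass $V$ and agree off $D_t$. The sets $D_t$ decrease to a pluripolar set, so the right-hand side tends to $0$. The same applies to each $u_i$. Hence the product has mass $V$ and is the limit, in total variation, of the truncated products. Finally we apply \eqref{cp} to the truncations and note that $\{u^t<v^t\}\nearrow\{u<v\}$.
\end{proof}

For Theorem \ref{alg} we need two consequences of a lower Ricci bound. The Bishop--Gromov inequality gives $\vol B(x,2)\le C\vol B(x,1)$ and a constant $A_0$ with
\begin{equation}\label{bg}
\vol B(x,1)\ge c\,e^{-A_0\varrho(x)} .
\end{equation}
Next, suppose that a smooth function $w\ge0$ satisfies
\begin{equation}\label{sub}
\int\langle\nabla\phi^2,\nabla w\rangle\,\om^n\le C_0\int(|\nabla\phi^2|+\phi^2)\,w\,\om^n
\end{equation}
for all compactly supported Lipschitz $\phi$. Moser's iteration, based on the local Sobolev inequality of Saloff-Coste \cite{SC}, gives
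\begin{equation}\label{moser}
w(x)\le\frac{C}{\vol B(x,1)}\int_{B(x,1)}w\,\om^n ,
\end{equation}
where $C$ depends only on $n$, $C_0$ and the Ricci bound.

\section{Proofs}

\begin{proof}[Proof of Theorem \ref{ma}]
\emph{Existence.} There are measures $\nu_j\nearrow\mu$ with $\nu_j\le C_j\om_{\psi_j}^n$ for some $\psi_j\in\cB$. To see this, truncate the densities in (P4) on finitely many balls. A bounded psh function on a ball can be made smooth near the boundary, without changing it on a smaller ball, by taking a maximum with $M(|z|^2-r^2)$. After a cut-off, a small multiple of it lies in $\cB$. We take for $\psi_j$ an average of such functions.

We first find $u_j\in\cB$ with
\begin{equation}\label{twist}
\om_{u_j}^n=e^{u_j/j}\mu_j,\qquad\mu_j:=\nu_j+\om^n/j .
\end{equation}
Consider all $v\in\cB$ with $\om_v^n\ge e^{v/j}\mu_j$. The function $\psi_j/2-C$ is one of them for large $C$. For any such $v$ we have $\om_v^n\ge2\om^n$ on $\{v>j\log2j\}$. Comparing $v$ with a constant in \eqref{cp}, we see that this set has volume zero, so $v\le j\log2j$. By Choquet's lemma and (P2), the family has a largest element $u_j$. Applying (P5) on balls whose boundaries are $\mu_j$-null shows that $u_j$ solves \eqref{twist}.

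Write $u_j=v_j+c_j$ with $v_j\in\cP_0$, and put $a_j=e^{c_j/j}$. By Lemma \ref{compact}, $v_j\le M$ for a locally bounded function $M$, and along a subsequence $v_j\to u\in\cP_0$. By \eqref{cp},
\[V=\int_{\{v_j>t\}}\om_{v_j}^n+\int_{\{v_j\le t\}}\om_{v_j}^n\le\int_{\{M>t\}}\om^n+a_je^{t/j}(1+1/j)V .\]
Letting $j\to\infty$ and then $t\to\infty$ gives $\liminf a_j\ge1$. So $b_k=\inf_{j\ge k}\min(a_j,1)$ increases to $1$. For $j\ge k$ we have
\[\om_{v_j}^n\ge b_k\,e^{\min(v_j,0)/k}\,\nu_k .\]
By (P2) the function $w_k=(\sup_{j\ge k}v_j)^*$, formed along the subsequence, satisfies the same inequality. Since $w_k\ge u$, this gives $\om_{w_k^t}^n\ge1_{\{u>-t\}}b_ke^{-t/k}\nu_k$. As $w_k\searrow u$, we obtain $\om_{u^t}^n\ge1_{\{u>-t\}}\mu$. Hence $\om_u^n\ge\mu$. The left side has mass at most $V$, so equality holds and $u\in\cE$.

\emph{Uniqueness.} Let $u,v\in\cE$ with $\om_u^n=\om_v^n=\mu$, and put $T=\om_u^{n-1}$. By (P3), $\om_v\we T\ge\mu$. The masses agree, so $\om_v\we T=\om_u\we T=\mu$.

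Suppose that $u-v$ is not constant $\mu$-almost everywhere. After adding a constant to $v$, the sets $A_+=\{u<v\}$ and $A_-=\{v<u\}$ have positive measure and $\mu(A_+)+\mu(A_-)=V$. By the existence part there are $\rho_\pm\in\cE$ with
\[\om_{\rho_\pm}^n=q_\pm^n\,1_{A_\pm}\mu,\qquad q_\pm:=(V/\mu(A_\pm))^{1/n}>1 .\]
By Lemma \ref{mass}, $\tau=\max(\rho_+,\rho_-,0)$ lies in $\cE$. The sets
\[D_s=\{(1-s)u+s\tau<(1-s)v+s\rho_+\},\qquad0<s<1,\]
are contained in $A_+$ and increase to it, up to a pluripolar set, as $s\searrow0$. Apply \eqref{cp} on $D_s$ with $k=1$ and cancel the terms $(1-s)\mu(D_s)$. With (P3) this yields
\[q_+\mu(D_s)\le\int_{D_s}\om_{\rho_+}\we T\le\int_{D_s}\om_\tau\we T .\]
Hence $q_+\mu(A_+)\le\int_{A_+}\om_\tau\we T$. The same argument, with the same $T$ and $\tau$, applies to $A_-$. Adding the two inequalities gives $V<V$. So we may assume that $u=v$ $\mu$-almost everywhere.

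We now show by descending induction on $k$ that $\om_u^k\we\om^{n-k}$ vanishes on $\{u<v\}$. This is true for $k=n$. Assume it for some $k\ge1$ and put $S=\om_u^{k-1}\we\om^{n-k}$. As $s\searrow0$, the sets
\[D'_s=\{(1-s)u+s(u^t+t)<(1-s)v\}\]
increase to $\{u<v\}$. By \eqref{cp} and the induction hypothesis,
\[s\int_{D'_s}\om\we S\le\int_{D'_s}\om_{(1-s)v}\we S\le s\int_{D'_s}\om_{u^t}\we S\le s\int_{\{u\le-t\}}\om_{u^t}\we S=s\int_{\{u\le-t\}}\om_u\we S .\]
The last equality holds because both measures have mass $V$ and agree on $\{u>-t\}$. Divide by $s$, let $s\searrow0$ and then $t\to\infty$. This completes the induction.

Thus $\{u<v\}$ has volume zero, and $u\ge v$. By symmetry $u=v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alg}]
Put $A=A_0+2$, with $A_0$ from \eqref{bg}. Let $E$ be one of the Hermitian line bundles $L^k$ or $K_X^{-1}\otimes L^k$. Each of them has bounded curvature. Let $H(E)$ be the space of holomorphic sections of $E$ with
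\[\|s\|^2:=\int_X|s|^2e^{A\varrho}\om^n<\infty,\]
and write $H_k=H(L^k)$. We need two lemmas, which are proved after the main argument.

\begin{lemma}\label{decay}
Every $s\in H(E)$ satisfies $|s|\le Ce^{-\varrho}$ and $|\nabla s|\le C$, with $C$ depending on $s$.
\end{lemma}

\begin{lemma}\label{dbar}
There is $k_0$ with the following property. Let $k\ge k_0$, and let $\psi$ be a decreasing limit of smooth functions $\psi_\varepsilon$ with $(k-k_0)\Theta+dd^c\psi_\varepsilon\ge0$. Let $\chi$ be a smooth compactly supported section of $E$, with $\psi$ bounded on the support of $\bar\partial\chi$. Then $\bar\partial v=\bar\partial\chi$ has a solution with
\[\int_X|v|^2e^{A\varrho-\psi}\om^n\le\int_X|\bar\partial\chi|^2e^{A\varrho-\psi}\om^n .\]
\end{lemma}

1. \emph{The ring of sections.} By Lemma \ref{decay}, $H_kH_l\subset H_{k+l}$. Apply Lemma \ref{dbar} with a compactly supported weight having logarithmic poles. It shows that, given finitely many points, $H(E)$ realizes all $1$-jets at these points for all large $k$.

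If $0\ne s\in H_k$, then $(k\Lambda)^{-1}\log|s|^2$ is $\om$-psh and bounded above, so it lies in $\cP$. By Lemma \ref{compact}, $s$ vanishes at $o$ to order at most $Ck$. Therefore
\begin{equation}\label{siegel}
\dim H_k\le Ck^n .
\end{equation}

2. \emph{A chart with polynomial bounds.} Fix $x_0\in X$. Choose $m$ and $s_0,\dots,s_n\in H_m$ such that $s_0(x_0)\ne0$ and the functions $f_i=s_i/s_0$ are coordinates at $x_0$. We may also choose $t\in H(K_X^{-1}\otimes L^m)$ with $t(x_0)\ne0$. The Wronskian
\[W=s_0^{n+1}\,df_1\we\dots\we df_n=\sum_{i=0}^n(-1)^is_i\,\nabla s_0\we\dots\we\widehat{\nabla s_i}\we\dots\we\nabla s_n\]
is a holomorphic section of $K_X\otimes L^{(n+1)m}$. It is bounded by Lemma \ref{decay}. Put
\[\sigma=s_0\,t\,W\in H_l,\qquad l=(n+3)m,\qquad U=\{\sigma\ne0\},\]
and scale $t$ so that $|\sigma|\le1$. The set $U$ is connected and contains $x_0$. We shall prove that it is an affine variety.

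The three factors of $\sigma$ are bounded, so $|s_0|\ge c|\sigma|$ and $|W|\ge c|\sigma|$. Hence the map $F=(f_1,\dots,f_n):U\to\C^n$ satisfies
\[|F|\le C|\sigma|^{-1},\qquad|dF|\le C|\sigma|^{-2},\qquad|df_1\we\dots\we df_n|\ge c|\sigma| .\]
By Cramer's rule, $|(dF)^{-1}|\le C|\sigma|^{-2n}$.

Let $x\in U$ and $\delta=|\sigma(x)|$. Since $\nabla\sigma$ is bounded, $\delta/2\le|\sigma|\le2\delta$ on the closed ball $\bar B(x,c\delta)$, which is compact by completeness. Segments issuing from $F(x)$ of length less than $r=c'\delta^{2n+1}$ therefore lift to paths starting at $x$ and staying in this ball. So $x$ has a neighbourhood $N_x\subset B(x,c\delta)$ which $F$ maps biholomorphically onto the Euclidean ball of centre $F(x)$ and radius $r$. Moreover $e^\varrho\le C/\delta$ on $N_x$, by Lemma \ref{decay} applied to $\sigma$. None of the constants depends on $x$.

3. \emph{A proper map.} Take $k$ with $kl\ge k_0+nm$. We apply Lemma \ref{dbar} on $L^{kl}$ with
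\[\chi=\theta\bigl(4|F-F(x)|/r\bigr)\sigma^k,\qquad\psi=n\log\sum_{i=1}^n|s_i-f_i(x)s_0|^2 .\]
Here $\chi$ is defined on $N_x$ and extended by zero. The functions $\psi_\varepsilon$ are obtained by adding $\varepsilon$ under the logarithm, and they satisfy $dd^c\psi_\varepsilon\ge-nm\Theta$.

On all of $X$ we have $e^\psi\le C\delta^{-2n}$. On the support of $\bar\partial\chi$,
\[e^{-\psi}\le C(\delta r)^{-2n},\qquad|\bar\partial\chi|\le C_k\delta^{k-2}r^{-1},\qquad e^{A\varrho}\le C\delta^{-A}.\]
The solution $v$ is holomorphic near $x$, where $e^{-\psi}$ is not integrable, so $v(x)=0$. Thus $s=\chi-v$ belongs to $H_{kl}$ and
\[|s(x)|=\delta^k,\qquad\|s\|^2\le C_k\delta^{2k-N},\]
where the exponent $N$ depends only on $n$ and $A$, and not on $k$.

Now fix $k$ such that also $2k\ge N+1$. By \eqref{siegel}, $H_{kl}$ has a finite orthonormal basis $e_1,\dots,e_p$. From $|s(x)|^2\le\|s\|^2\sum|e_j(x)|^2$ we get $\sum|e_j(x)|^2\ge c\delta^N$. So the holomorphic map $\Phi=(e_j/\sigma^k)_j:U\to\C^p$ satisfies
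\begin{equation}\label{proper}
|\Phi|^2\ge c\,|\sigma|^{-1}.
\end{equation}
The sets $\{|\sigma|\ge\delta\}$ are compact by Lemma \ref{decay}. Hence $\Phi$ is proper.

4. \emph{The set $U$ is affine.} Let $\mathcal A=\bigcup_{j\ge1}\sigma^{-j}H_{jl}$. This is a subalgebra of $\mathcal O(U)$, hence a domain. By Step 1 it separates points and tangent vectors of $U$.

Polynomials of degree at most $d$ in the components of $\Phi$ lie in $\sigma^{-dk}H_{dkl}$. By \eqref{siegel}, the Zariski closure $Z$ of $\Phi(U)$ has dimension $n'\le n$. A generic linear projection $P:\C^p\to\C^{n'}$ satisfies $|z|\le C(1+|Pz|)$ on $Z$. Then $\pi=P\circ\Phi:U\to\C^{n'}$ is proper. Its fibres are compact analytic sets, and they are finite because $-\log|\sigma|^2$ is strictly psh on $U$. Hence $n'=n$, and $\pi$ is a branched covering of some finite degree $D$.

Every $f\in\mathcal A$ is bounded by a constant times a power of $|\sigma|^{-1}$. By \eqref{proper} it grows at most polynomially in $|\pi|$. The elementary symmetric functions of its values on the fibres of $\pi$ are therefore entire functions of polynomial growth, that is, polynomials. So every element of $\mathcal A$ is integral of degree at most $D$ over $\C[\pi_1,\dots,\pi_n]$.

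By the primitive element theorem, the fraction field of $\mathcal A$ has degree at most $D$ over $\C(\pi_1,\dots,\pi_n)$. The integral closure of the polynomial ring in this field is a finite module. Hence $\mathcal A$ is a finitely generated algebra of dimension $n$.

Any finite set of generators of $\mathcal A$ defines a proper injective immersion of $U$ into an affine space. The image is a closed $n$-dimensional submanifold of that space, contained in the irreducible $n$-dimensional variety $\operatorname{Spec}\mathcal A$. This variety is also analytically irreducible, so it equals the image.

5. \emph{Gluing the charts.} Cover a given compact set by finitely many sets $U_i=\{\sigma_i\ne0\}$ as above, with $\sigma_i\in H_{l_i}$ and algebras $\mathcal A_i$. Let $X'=\bigcup U_i$. For a large common multiple $d$ of the $l_i$, each $\mathcal A_i$ is generated by $\sigma_i^{-d/l_i}H_d$.

Consider the map from $X'$ to projective space given by $H_d$. The preimage of the affine chart defined by $\sigma_i^{d/l_i}$ is $U_i$. By Step 4, $U_i$ is embedded as a closed algebraic submanifold of this chart. So $X'$ is embedded as a closed algebraic submanifold of the union of the charts. This proves (1).

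For (2), choose such an $X'$ for which $Y=X\setminus X'$ has the smallest dimension. Suppose that $Y\ne\emptyset$ and let $q=n-\dim Y$. In the exact sequence of real cohomology
\[H^{2q-1}(X')\to H^{2q}(X,X')\to H^{2q}(X),\]
the first term is finite-dimensional because $X'$ is quasi-projective. The last one is finite-dimensional by assumption. The middle term is the top Borel--Moore homology of $Y$, which has one factor $\mathbb R$ for each irreducible component of maximal dimension. So there are finitely many such components. Adding to $X'$ one chart around a point of each lowers $\dim Y$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{decay}]
The curvature of $E$ is bounded, so $\Delta|s|^2\ge-C|s|^2$. By \eqref{moser} and \eqref{bg},
\[|s(x)|^2\le Ce^{(A_0-A)\varrho(x)}\|s\|^2=Ce^{-2\varrho(x)}\|s\|^2 .\]

Next consider the $E$-valued $1$-form $\xi=\nabla s$. The form $d_\nabla\xi$ is the curvature applied to $s$. As $s$ is holomorphic, $d_\nabla^*\xi$ is a multiple of the trace of the curvature times $s$. Both are therefore bounded.

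The Weitzenb\"ock formula for $E$-valued $1$-forms involves only the Ricci curvature and the curvature of $E$. For compactly supported Lipschitz $\phi$ it gives
\[\int|\nabla(\phi\xi)|^2\le\int|d_\nabla(\phi\xi)|^2+|d^*_\nabla(\phi\xi)|^2+C\phi^2|\xi|^2 .\]
The integrand on the left is at least $|\nabla\phi|^2|\xi|^2+\frac12\langle\nabla\phi^2,\nabla|\xi|^2\rangle$. Since $|d\phi\we\xi|^2+|\iota_{\nabla\phi}\xi|^2=|\nabla\phi|^2|\xi|^2$, the integrand on the right is at most
\[|\nabla\phi|^2|\xi|^2+C|\nabla\phi^2||\xi|+C\phi^2(1+|\xi|^2).\]
So $w=1+|\xi|^2$ satisfies \eqref{sub}.

Finally, pair $d_\nabla^*\xi$ with $\phi^2s$, where $\phi$ is a cut-off between $B(x,1)$ and $B(x,2)$. This gives $\int_{B(x,1)}|\xi|^2\le C\vol B(x,2)\le C\vol B(x,1)$. By \eqref{moser}, $w$ is bounded.
\end{proof}

\begin{proof}[Proof of Lemma \ref{dbar}]
This is Agmon's argument \cite{Ag} applied to the standard $L^2$ estimate \cite{De1}. By taking a weak limit we may assume that $\psi$ is smooth. In this proof norms are taken in $L^2(e^{-\psi}\om^n)$.

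View $E$-valued $(0,1)$-forms as $(n,1)$-forms with values in $K_X^{-1}\otimes E$. With the weight $\psi$, this bundle has curvature at least $(k_0-C)\om$. Put $D=\bar\partial+\bar\partial^*$. By completeness and the Bochner--Kodaira--Nakano inequality, $\|D\beta\|^2\ge\lambda\|\beta\|^2$ for all $(0,1)$-forms $\beta$ in the domain of $D$. The constant $\lambda$ is independent of $k$ and $\psi$, and tends to infinity with $k_0$.

So we can solve $D^2\beta=\bar\partial\chi$. Then $\bar\partial\beta=0$, and $v=D\beta$ satisfies $\bar\partial v=\bar\partial\chi$. Let $h=e^{A\min(\varrho,R)/2}$. This function is bounded and $|\nabla h|\le Ah$. Therefore
\[\|D(h\beta)\|^2=\operatorname{Re}\langle D\beta,D(h^2\beta)\rangle+\|[D,h]\beta\|^2\le\|h\bar\partial\chi\|\,\|h\beta\|+C^2A^2\|h\beta\|^2,\]
with $C$ depending only on $n$.

Choose $k_0$ so that $\lambda\ge\max(16,4C^2A^2)$. From $\|h\beta\|\le\lambda^{-1/2}\|D(h\beta)\|$ we get $\|D(h\beta)\|\le\frac13\|h\bar\partial\chi\|$. Hence
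\[\|hv\|\le\|D(h\beta)\|+CA\|h\beta\|\le\|h\bar\partial\chi\|,\]
and we let $R\to\infty$.
\end{proof}

\section{Observations and Corollaries}

\begin{corollary}\label{char}
A connected complex manifold is biholomorphic to a smooth quasi-projective variety if and only if it has finite Betti numbers and carries a Hermitian holomorphic line bundle whose curvature form is a complete K\"ahler metric of finite volume and bounded Ricci curvature.
\end{corollary}

\begin{proof}
One direction is Theorem \ref{alg}. For the other, write the variety as the complement of a simple normal crossing divisor $\sum\{s_i=0\}$ in a projective manifold. Add $-\sum dd^c\log(\log|s_i|^2)^2$, with the $|s_i|$ small, to the curvature of a high power of an ample line bundle. The result is the Carlson--Griffiths metric \cite{CG}, which is complete and has finite volume and bounded curvature; see \cite{TY,Au}.
\end{proof}

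\begin{corollary}
Let $(X,\om)$ be complete of finite volume with $-C\om\le\Ric\om\le-c\,\om$, $c>0$. Then, off a proper analytic subset, $X$ is a quasi-projective manifold of log general type. If the even Betti numbers are finite, this holds for $X$ itself.
\end{corollary}

\begin{proof}
Apply Theorem \ref{alg} to a power of $K_X$. The embedding is given by bounded sections $s$ of some $K_X^k$, and these satisfy $\int|s|^{2/k}\om^n<\infty$. Such pluricanonical forms have at most logarithmic poles on a normal crossing compactification \cite{Sa}.
\end{proof}

\begin{observation}
The hypotheses of Theorem \ref{ma} are needed. On $\C$ with a complete metric of finite area, $0$ and $\operatorname{Re}z$ have the same Monge--Amp\`ere measure, so one cannot admit all $\om$-psh functions of full mass. On the Euclidean unit ball, $0$ and $\operatorname{Re}z_1$ are bounded and have the same measure, so completeness cannot be omitted.
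\end{observation}

\begin{observation}
Theorem \ref{alg} fails without a curvature assumption. The surface $\C\setminus\mathbb Z$ has a complete metric of finite area, obtained by adding cusps of summable areas to such a metric on $\C$. On an open Riemann surface every smooth real $(1,1)$-form is the curvature of a metric on the trivial bundle. Yet no open subset of $\C\setminus\mathbb Z$ with discrete complement is quasi-projective.
\end{observation}

\begin{observation}
Two questions are not settled here. We do not prove that the solution in Theorem \ref{ma} is smooth when $\mu$ is a smooth volume form. Also, finiteness of the Betti numbers is necessary for the conclusion of Theorem \ref{alg}(2), but we do not know whether it is automatic for K\"ahler--Einstein metrics of finite volume.
\end{observation}

\begin{thebibliography}{BEGZ}
\bibitem[Ag]{Ag} S.~Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton Univ. Press, 1982.
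\bibitem[Au]{Au} H.~Auvray, The space of Poincar\'e type K\"ahler metrics on the complement of a divisor, J. Reine Angew. Math. 722 (2017).
\bibitem[BT1]{BT1} E.~Bedford, B.~A.~Taylor, A new capacity for plurisubharmonic functions, Acta Math. 149 (1982).
\bibitem[BT2]{BT2} E.~Bedford, B.~A.~Taylor, Fine topology, \v Silov boundary, and $(dd^c)^n$, J. Funct. Anal. 72 (1987).
\bibitem[Bl]{Bl} Z.~B\l ocki, Uniqueness and stability for the complex Monge--Amp\`ere equation on compact K\"ahler manifolds, Indiana Univ. Math. J. 52 (2003).
\bibitem[BEGZ]{BEGZ} S.~Boucksom, P.~Eyssidieux, V.~Guedj, A.~Zeriahi, Monge--Amp\`ere equations in big cohomology classes, Acta Math. 205 (2010).
\bibitem[CG]{CG} J.~Carlson, P.~Griffiths, A defect relation for equidimensional holomorphic mappings between algebraic varieties, Ann. of Math. 95 (1972).
\bibitem[Ce]{Ce} U.~Cegrell, Pluricomplex energy, Acta Math. 180 (1998).
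\bibitem[CY]{CY} S.-Y.~Cheng, S.-T.~Yau, On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation, Comm. Pure Appl. Math. 33 (1980).
\bibitem[DDL]{DDL} T.~Darvas, E.~Di Nezza, C.~H.~Lu, Log-concavity of volume and complex Monge--Amp\`ere equations with prescribed singularity, Math. Ann. 379 (2021).
\bibitem[De1]{De1} J.-P.~Demailly, Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).
\bibitem[De2]{De2} J.-P.~Demailly, Mesures de Monge--Amp\`ere et caract\'erisation g\'eom\'etrique des vari\'et\'es alg\'ebriques affines, M\'em. Soc. Math. France 19 (1985).
\bibitem[Di1]{Di1} S.~Dinew, An inequality for mixed Monge--Amp\`ere measures, Math. Z. 262 (2009).
\bibitem[Di2]{Di2} S.~Dinew, Uniqueness and stability in $\mathcal E(X,\omega)$, arXiv preprint (2008); published as Uniqueness in $\mathcal E(X,\omega)$, J. Funct. Anal. 256 (2009).
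\bibitem[Ga]{Ga} M.~Gaffney, A special Stokes's theorem for complete Riemannian manifolds, Ann. of Math. 60 (1954).
\bibitem[GZ]{GZ} V.~Guedj, A.~Zeriahi, The weighted Monge--Amp\`ere energy of quasiplurisubharmonic functions, J. Funct. Anal. 250 (2007).
\bibitem[Ko]{Ko} S.~Ko\l odziej, Weak solutions of equations of complex Monge--Amp\`ere type, Ann. Polon. Math. 73 (2000).
\bibitem[Mo]{Mo} N.~Mok, An embedding theorem of complete K\"ahler manifolds of positive bisectional curvature onto affine algebraic varieties, Bull. Soc. Math. France 112 (1984).
\bibitem[MZ]{MZ} N.~Mok, J.-Q.~Zhong, Compactifying complete K\"ahler--Einstein manifolds of finite topological type and bounded curvature, Ann. of Math. 129 (1989).
\bibitem[NT]{NT} A.~Nadel, H.~Tsuji, Compactification of complete K\"ahler manifolds of negative Ricci curvature, J. Differential Geom. 28 (1988).
\bibitem[Sa]{Sa} F.~Sakai, Kodaira dimensions of complements of divisors, in \emph{Complex analysis and algebraic geometry}, Iwanami Shoten, 1977.
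\bibitem[SC]{SC} L.~Saloff-Coste, Uniformly elliptic operators on Riemannian manifolds, J. Differential Geom. 36 (1992).
\bibitem[SY]{SY} Y.-T.~Siu, S.-T.~Yau, Compactification of negatively curved complete K\"ahler manifolds of finite volume, Ann. of Math. Stud. 102 (1982).
\bibitem[TY]{TY} G.~Tian, S.-T.~Yau, Existence of K\"ahler--Einstein metrics on complete K\"ahler manifolds and their applications to algebraic geometry, in \emph{Mathematical aspects of string theory}, World Scientific, 1987.
\bibitem[Xi]{Xi} Y.~Xing, Continuity of the complex Monge--Amp\`ere operator, Proc. Amer. Math. Soc. 124 (1996).
\bibitem[Ye]{Ye} S.-K.~Yeung, Compactification of K\"ahler manifolds with negative Ricci curvature, Invent. Math. 106 (1991).
\end{thebibliography}
\end{document}
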